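\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{innerrep}{Theorem}
\newenvironment{thmrep}[1]{\renewcommand\theinnerrep{#1}\innerrep}{\endinnerrep}
\theoremstyle{definition}
\newtheorem{dff}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\sym}{\mathfrak{S}}
\newcommand{\alt}{\mathfrak{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cox}{\Gamma^{\mathrm{Cox}}_m(\mathcal{G})}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\sgn}{sgn}

\title{Subgroup growth of high-power quotients of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

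\begin{document}

\begin{abstract}
We give an asymptotic equivalent for the number of index $n$ subgroups in the quotient of a free group by sufficiently high powers of finitely many words. It follows from a local limit theorem for word maps on symmetric groups that is valid for permutations of bounded order. We also compute the factorial growth rate of Coxeter groups with a large odd label.
\end{abstract}

\maketitle

\section{Introduction}

For a finitely generated group $\Gamma$, let $s_n(\Gamma)$ count its subgroups of index $n$ and $h_n(\Gamma)$ its homomorphisms to the symmetric group $\sym_n$. When $s_n(\Gamma)$ grows factorially, an asymptotic equivalent is known for only a few families. Among them are free products of finite groups, Fuchsian groups, and the free products of virtually cyclic right-angled Coxeter groups treated by Baik, Petri and Raimbault \cite{BPR2}.

In each of these cases one starts from an exact formula for $h_n(\Gamma)$, given by a generating function or a sum over characters. For a general presentation no usable formula of this kind is known, even when there is a single relation.

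\subsection{New results}
Let $F_d$ be the free group on $x_1,\ldots,x_d$, with $d\geq 2$. We call non-trivial words $w_1,\ldots,w_r\in F_d$ \emph{independent} if none is a proper power and $w_i$ is not conjugate to $w_j^{\pm1}$ for $i\neq j$. We consider the groups
\begin{equation}\label{eq_gamma}
\Gamma=\langle x_1,\ldots,x_d \mid w_1^{m_1},\ldots,w_r^{m_r}\rangle,
\qquad \mu_\Gamma=d-1-\sum_{j=1}^r\frac1{m_j}.
\end{equation}

\begin{thmrep}{\ref{thm_subgrps}}
Let $w_1,\ldots,w_r$ be independent and let all the $m_j$ be sufficiently large in terms of these words. Then, as $n\to\infty$,
\[
s_n(\Gamma)\sim A_\Gamma\; n^{1+C_\Gamma}\,
\exp\Bigg(\sum_{j=1}^r\;\sum_{t\mid m_j,\ t<m_j}\frac{n^{t/m_j}}{t}\Bigg)\; n!^{\mu_\Gamma},
\]
with the explicit constants $A_\Gamma>0$ and $C_\Gamma$ of Definition \ref{def_csts}.
\end{thmrep}

Moreover, almost all of these subgroups are maximal (Corollary \ref{cor_max}). Any number of words is allowed, and they may share variables in any way. For instance, the theorem applies to the one-relator group with relator $w^m$, for every non-power $w$ and all large $m$.

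The lower bound on the exponents has to depend on the words. Indeed, $\langle x,y\mid (x^ay^a)^m\rangle$ surjects onto $\ZZ/a\ZZ*\ZZ/a\ZZ$, whose factorial growth rate $1-2/a$ exceeds $1-1/m$ as soon as $a>2m$. These presentations are $C'(1/m)$, so no metric small cancellation condition by itself implies the formula.

We deduce Theorem \ref{thm_subgrps} from a local limit theorem. Write $z(g)$ for the order of the centralizer of $g\in\sym_n$. Call $I\subset\{1,\ldots,r\}$ \emph{even} if every generator has even exponent sum in $\prod_{j\in I}w_j$, and put
\[\kappa(g_1,\ldots,g_r)=\sum_{I\text{ even}}\;\prod_{j\in I}\sgn(g_j).\]
This is the number of even sets if the signs of the $g_j$ are possible signs of the words, and is zero otherwise.

\begin{thmrep}{\ref{thm_llt}}
Let $w_1,\ldots,w_r$ be independent and let $\sigma$ be uniform in $\sym_n^d$. There is $\eps>0$ such that
\[
\PP\big(w_j(\sigma)\text{ is conjugate to }g_j\text{ for all }j\big)
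=\frac{\kappa(g_1,\ldots,g_r)+O(n^{-\eps})}{z(g_1)\cdots z(g_r)},
\]
uniformly over all $g_j\in\sym_n$ having at most $n^{\eps}$ points on cycles of length less than $1/\eps$.
\end{thmrep}

The point is that all the cycles may have bounded length. The probability is then a negative power of $n!$, far below the scale seen by convergence in distribution.

Theorem \ref{thm_subgrps} applies to the rotation subgroup of every Coxeter group of rank $v\geq3$ whose finite labels $m_{ij}$ are large in terms of $v$. That subgroup is generated by $x_2,\ldots,x_v$, with relators $x_i^{m_{1i}}$ and $(x_i^{-1}x_j)^{m_{ij}}$. The Coxeter groups themselves behave differently. For a graph $\mathcal G$, let $\cox$ be generated by involutions $\tau_i$, one for each vertex, with a relator $(\tau_i\tau_j)^m$ for each edge.

\begin{thmrep}{\ref{thm_cox}}
Let $\mathcal G$ be connected, with $v$ vertices and at least $v$ edges. If $m$ is odd and large in terms of $v$, then
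\[\limsup_{n\to\infty}\frac{\log s_n(\cox)}{n\log n}=\frac v2-1-\frac{v}{2m},\]
and this is a limit along the multiples of $m$.
\end{thmrep}

Whereas $\mu_\Gamma$ is minus the Euler characteristic of $\Gamma$, this rate is strictly larger than minus the Euler characteristic whenever $\mathcal G$ has more than $v$ edges. We do not obtain an asymptotic equivalent for these groups.

\subsection{Idea of the proof}
We first bound the expectation of $\prod_j\chi_j(w_j(\sigma))$ by a negative power of the largest degree, multiplied by moments of the characters $\chi_j$ (Proposition \ref{prp_char}). This is useful when the Young diagrams are almost contained in a few rows and columns. For other diagrams the moments are too large.

We therefore use a different expansion of a conjugacy class. We cut its long cycles into towers of height about $H$ and expand the permutation that glues the towers together. The terms with thin diagrams are covered by the bound above.

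For a term with a thick diagram, we rewire two sets of edges in the Schreier graph of $\sigma$, using permutations $\alpha$ and $\beta$. The sets are chosen so that some towers see only the product $\alpha\beta$, and see it many times, while the other relevant towers see only $\alpha$ or only $\beta$. Quasirandomness then gives a saving whose exponent is proportional to $H$. For large $H$ this beats all the losses (Proposition \ref{prp_main}).

\subsection{Notes and references}
M\"uller \cite{Mul1} determined the subgroup growth of free products of finite groups. Fuchsian groups were treated by Liebeck and Shalev \cite{LiS} and by M\"uller and Schlage-Puchta \cite{MSP}, and torus knot groups by Baker and Petri \cite{BP}. Larsen, Shalev and Tiep \cite{LST} treated one-relator groups whose relator is a product of many short words in disjoint variables. For right-angled Artin and Coxeter groups see \cite{BPR1}, and for general background \cite{LuS}.

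The short cycles of a word in random permutations were studied by Nica \cite{Nic}. Expectations of stable characters, which have boundedly many boxes outside the first row, were estimated by Hanany and Puder \cite{HP} and Cassidy \cite{Cas1}; see also \cite{Cas2,TS}. Here we need estimates for all the characters.

Several ideas below have earlier sources. The quasirandomness inequality is that of Gowers \cite{Gow}, and its use was suggested by the interleaved products of Gowers and Viola \cite{GV}. The degree bound in Lemma \ref{lem_towers} is related to the character bound of Fomin and Lulov \cite{FL}. The derived words of Section \ref{sec_char} are the higher block codes of symbolic dynamics. Lemma \ref{lem_bad} counts coincidences in the manner of Broder and Shamir \cite{BS}.

\section{Preliminaries}

\subsection{Notation and set-up}
We write $[n]=\{1,\ldots,n\}$. Permutations act on the right, and $\cyc(g)$ is the number of cycles of $g$.

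We fix independent words $w_1,\ldots,w_r$, cyclically reduced and of total length $L$. The tuple $\sigma$ is uniform in $\sym_n^d$, and inside expectations we write $w_j$ for $w_j(\sigma)$. The letters $C,c$ denote positive constants that depend only on $d$ and the words and may change from line to line. We always assume $n$ large in terms of all fixed parameters.

\begin{lem}\label{lem_overlap}
Read $2L$ consecutive letters of one of the cyclic words $w_j^{\pm1}$. The result determines $j$, the sign and the starting position.
\end{lem}

\begin{proof}
Two sequences with periods at most $L$ that agree in $2L$ consecutive places are equal, by the theorem of Fine and Wilf. The claim follows from independence, because no non-trivial element of $F_d$ is conjugate to its inverse.
\end{proof}

\subsection{Characters of symmetric groups}
For a partition $\lambda$, let $V_\lambda$ be the real orthogonal irreducible representation, $\chi_\lambda$ its character, $d_\lambda$ its degree and $e_\lambda$ its central idempotent. Norms of functions refer to the uniform probability measure. If $V$ has character $\chi$, then $\|\chi\|_{2L}^{2L}$ is the dimension of the invariants in $V^{\otimes 2L}$. Hence this norm can only decrease on passing to a subrepresentation. For an integer $x\geq1$, the function $x^{\cyc}$ is the character of $(\RR^x)^{\otimes n}$, and
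\begin{equation}\label{eq_cyc}
\EE_g\, x^{\cyc(g)}=\binom{n+x-1}{n}\leq (n+1)^x.
\end{equation}

We use two published estimates. By \cite{LiS}, for each $s>0$,
\begin{equation}\label{eq_zeta}
\sup_n\sum_{\lambda\vdash n}d_\lambda^{-s}<\infty.
\end{equation}
In particular $\zeta(t):=\sum_{d_\lambda\leq t}d_\lambda^2\leq Ct^3$ in every symmetric group. By \cite[Theorem 1.1]{LaS}, if $\eta>0$ and $H$ are fixed and $g\in\sym_n$ has at most $n^\eta$ points on cycles shorter than $H$, then
\begin{equation}\label{eq_LS}
|\chi_\lambda(g)|\leq d_\lambda^{\eta+1/H+o(1)},
\end{equation}
uniformly in $\lambda$ and $g$.

Next, let $\Phi,u,v$ be functions bounded by $1$ on a finite group. If $\Phi$ is a combination of matrix coefficients of irreducible representations of degree at least $D$, then
\begin{equation}\label{eq_quasi}
\big|\EE_{\alpha,\beta}\,u(\alpha)v(\beta)\Phi(\alpha\beta)\big|\leq D^{-1/2}.
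\end{equation}
Indeed, the non-zero singular values of the kernel $\Phi(\alpha\beta)$ have multiplicity at least $D$, and their squares sum to at most $1$.

Let $\nu^{[q]}$ be the diagram $\nu$ with its first $q$ rows and columns deleted. Deleting the first row amounts to removing a horizontal strip, and similarly for columns. Pieri's rule therefore gives a Young subgroup $Y$ with at most $2q$ blocks, and a linear character $\epsilon_Y$, such that
\begin{equation}\label{eq_pieri}
V_\nu \text{ restricted to } Y\times\sym_{|\nu^{[q]}|}\text{ contains }\epsilon_Y\otimes V_{\nu^{[q]}}.
\end{equation}
We write $e_Y=\EE_{y\in Y}\,\epsilon_Y(y)y$.

\begin{lem}\label{lem_deg}
(a) For $q\geq3$ we have $d_\nu\geq(q/e)^{|\nu^{[q]}|}$.

(b) Fix $0<\eta<1/6$. If $\lambda\vdash n$ and $d_\lambda<\exp(n^{2\eta})$, then $\|\chi_\lambda\|_{2L}\leq d_\lambda^{3\eta}$.
\end{lem}

\begin{proof}
(a) If $(i,j)\in\nu$ and $i,j>q$, the antidiagonal of $\nu$ through $(i-q,j)$ has at least $q$ boxes. So at least $|\nu^{[q]}|$ boxes lie on such antidiagonals. Filling the antidiagonals one after another, each in any order, gives standard tableaux. Now use $a!\geq(a/e)^a$.

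(b) After transposing, we may assume $\lambda_1\geq\sqrt n$. Put $t=n-\lambda_1$. For $t'\leq\min(t,\lambda_1)$ we have $d_\lambda\geq\binom{\lambda_1}{t'}$. To see this, keep only $t'$ boxes below the first row, put $1,\ldots,t'$ in the first row, and choose the entries of the lower rows among the other numbers. It follows that $t\leq n^{2\eta}$, and then that $d_\lambda\geq((n-t)/t)^t$. Since $V_\lambda\subset(\RR^n)^{\otimes t}$ and $\sym_n$ has at most $(2Lt)^{2Lt}$ orbits on $[n]^{2Lt}$, we get $\|\chi_\lambda\|_{2L}\leq(2Lt)^t\leq d_\lambda^{3\eta}$.
\end{proof}

\section{Characters of words}\label{sec_char}

\begin{prp}\label{prp_char}
Let $\chi_1,\ldots,\chi_r$ be characters of $\sym_n$ and put $M=\max_j\|\chi_j\|_{2L}$. Then $|\EE\prod_j\chi_j(w_j)|\leq M^L$. If the $\chi_j$ are irreducible and $D$ is their largest degree, then
\[\Big|\EE\prod_j\chi_j(w_j)\Big|\leq C\,M^LD^{-c_0},\qquad c_0=\tfrac12(100L^2)^{-2L}.\]
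\end{prp}

\begin{proof}
For $t\geq1$, a \emph{$t$-weight} is a product $\phi=\prod_a\phi_a(\sigma_a)$ over the generators $a$ occurring in the words. Here each $\phi_a$ is real, bounded by $1$, and a combination of matrix coefficients of irreducible representations of degree at most $t$. Let $Z_0(t)$ be the supremum of $|\EE\,\phi\prod_j\chi_j(w_j)|$ over all $t$-weights.

Put $f_t=\sum_{d_\lambda\leq t}d_\lambda\chi_\lambda$, so that $\|f_t\|_\infty=\|f_t\|_2^2=\zeta(t)$. In any representation, $P_t=\EE_gf_t(g)g$ projects onto the constituents of degree at most $t$.

\emph{A tensor network.} Suppose $a^{\pm1}$ occurs $\ell_a$ times. Let $V_a$ be the tensor product, over these occurrences, of the representation attached to the word in question. Put
\[T_a=\EE_g\phi_a(g)g\in\mathrm{End}(V_a)=V_a\otimes V_a,\]
and regard the two factors as the two \emph{ends} of $a$. The representations are orthogonal. So the weighted average is obtained from $\bigotimes_aT_a$ by contracting, for any two cyclically consecutive letters, the terminal index of the first with the initial index of the second. We call these $L$ contractions \emph{wires}. As the words are cyclically reduced, no wire joins an end to itself.

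We have $T_a=P_tT_aP_t$ and $\|T_a\|\leq1$. By H\"older's inequality, the rank of $T_a$ is at most $\operatorname{tr}P_t\leq\zeta(t)M^{\ell_a}$. Singular value decompositions now express the average as a combination, with coefficients in $[0,1]$, of at most $\zeta(t)^LM^L$ terms. Each term is a contraction of unit vectors, one in $P_tV_a$ for each end of each $a$.

Contracting two tensors along all the wires between them gives a tensor whose norm is at most the product of their norms. So each term has modulus at most $1$. For $\phi=1$ the rank of $T_a$ is at most $M^{\ell_a}$, which proves the first assertion.

\emph{Inserting projections.} A \emph{turn} is the set of wires between two given ends. It corresponds to the occurrences of a two-letter word $xy$ and of its inverse. Let $t'\geq t$. We claim that inserting $P_{t'}$ on every turn changes each term by at most $L\zeta(t)t'^{-1/4}$.

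Insert the projections one at a time. We then have to bound a term with $1-P_{t'}$ on one turn and $P_{t'}$ on some others. Let $v\in V'\otimes V''$ be the vector at one end of that turn, where $V'$ carries the wires of the turn. Take unit vectors $v'\in(1-P_{t'})V'$ and $v''\in V''$. By Schur orthogonality, $g\mapsto\langle gv',v'\rangle$ has $L^2$-norm at most $t'^{-1/2}$. Hence
\[
\langle v,v'\otimes v''\rangle^2\leq\|P_t(v'\otimes v'')\|^2
=\EE_gf_t(g)\langle gv',v'\rangle\langle gv'',v''\rangle\leq(\zeta(t)/t')^{1/2}.
\]
So $((1-P_{t'})\otimes1)v$, seen as an operator $V'\to V''$, has norm at most $(\zeta(t)/t')^{1/4}$. Contracting this turn first proves the claim.

\emph{Derived words.} Introduce a new generator $[xy]$ for each turn, with $[y^{-1}x^{-1}]=[xy]^{-1}$. The \emph{derived word} of $y_1y_2\cdots y_\ell$ is $[y_1y_2][y_2y_3]\cdots[y_\ell y_1]$. The derived words are cyclically reduced and have total length $L$.

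Inserting $P_{t'}$ on all turns means inserting an independent uniform permutation $h_{[xy]}$, with weight $f_{t'}(h_{[xy]})$, between consecutive letters $x$ and $y$. For a generator $a$ put $p(a)=\sigma_a$ and $p(a^{-1})=1$, so that each letter $x$ has value $p(x^{-1})^{-1}p(x)$. Substitute
\[h'_{[xy]}=p(x)\,h_{[xy]}\,p(y^{-1})^{-1},\]
which is compatible with inversion. Each word becomes conjugate to its derived word evaluated at $h'$. For fixed $\sigma$, the weight on $h'$ is a product of translates of $f_{t'}$.

Let $Z_i$ be the analogue of $Z_0$ after $i$ derivations. We have shown that
\[Z_i(t)\leq L\,\zeta(t)^{L+1}M^Lt'^{-1/4}+\zeta(t')^LZ_{i+1}(t').\]
After $i$ derivations the letters correspond to subwords of length $i+1$. By Lemma \ref{lem_overlap}, after $2L$ derivations each generator occurs only once. Hence $Z_{2L}(t)=0$ for $t<D$.

We may assume $D>1$. Put $t_{2L}=\sqrt D$ and $t_i=t_{i+1}^{1/(100L^2)}$. Iterating, we get
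\[Z_0(t_0)\leq CM^L\sum_{i<2L}t_i^{12L^2}t_{i+1}^{-1/4}\leq CM^Lt_0^{-1}=CM^LD^{-c_0}.\qedhere\]
\end{proof}

From now on $\eta=c_0/(10L)$. Since $r\leq L$, the proposition and \eqref{eq_zeta} give the following.

\begin{cor}\label{cor_sum}
For a tuple $(\lambda_j)$ write $D=\max_jd_{\lambda_j}$. Then
\[\sum D^{2r\eta}\,\Big|\EE\prod_j\chi_{\lambda_j}(w_j)\Big|\leq CD_0^{-c_0/4},\]
where the sum is over the tuples with $D\geq D_0$ and $\max_j\|\chi_{\lambda_j}\|_{2L}\leq D^{3\eta}$.
\end{cor}

The first assertion of the proposition and \eqref{eq_cyc} also give, for integers $x\geq1$,
\begin{equation}\label{eq_wordcyc}
\EE\,x^{\cyc(w_1)+\cdots+\cyc(w_r)}\leq(n+1)^{x^{2L}}.
\end{equation}

\section{Towers}

\subsection{Decomposing a conjugacy class}
Fix $H\geq2$ and $g\in\sym_n$. Call a cycle \emph{short} if its length is less than $H$. Let $k$ be the number of points on short cycles. Factor $z(g)=z_{<H}\,z_{\geq H}$ according to cycle lengths, so that $z_{<H}\leq n^k$.

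Cut every other cycle into arcs whose numbers of points lie in $[H,2H)$. We call these arcs \emph{towers}, their sizes \emph{heights} and their first points \emph{roots}. Let $R$ be the set of roots. For $\theta\in\sym(R)$, let $g_\theta$ agree with $g$, except that it sends the last point of the tower of $\rho$ to $\rho\theta$. Then $g=g_{\theta_0}$ for some $\theta_0$, and $g_\theta=g\theta_0^{-1}\theta$. All the $g_\theta$ have the same short cycles.

For a function $\psi$ on $\sym(R)$, define the class function
\[F_\psi(h)=\EE_\theta\,\psi(\theta)\,\big|\{\pi\in\sym_n:\pi^{-1}g_\theta\pi=h\}\big|.\]
We write $U$ for $F_\psi$ when $\psi=1$. For $\nu\vdash|R|$ we write $F_\nu$ when $\psi(\theta)=d_\nu\chi_\nu(\theta_0^{-1}\theta)$. The orthogonality relations show that $\sum_\nu F_\nu$ is $z(g)$ times the indicator of the class of $g$, and that
\[F_\nu=\sum_{\lambda\vdash n}a(\lambda,\nu)\chi_\lambda,\qquad a(\lambda,\nu)=\chi_\lambda(ge_\nu).\]

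\begin{lem}\label{lem_towers}
(a) We have $|F_\nu|\leq d_\nu^2U$ and $U(h)\leq z_{<H}(2H)^{\cyc(h)}$. Moreover, $U(h)=0$ unless $h$ has as many short cycles as $g$.

(b) If $a(\lambda,\nu)\neq0$, then $d_\lambda\geq d_\nu^H$ and, for every integer $N\geq1$,
\[\|\chi_\lambda\|_{2L}\leq n^{k+2H|\nu^{[N]}|}\,(n+1)^{(4H^2N)^{2L}}.\]
\end{lem}

\begin{proof}
(a) Only the bound on $U$ needs proof. We count the pairs $(\theta,\pi)$ with $\pi^{-1}g_\theta\pi=h$. On the short cycles there are at most $z_{<H}$ choices for $\pi$. Fix a base point on each long cycle of $h$. The rest of $\pi$ is determined by the positions of the base points within their towers, and by the order in which the towers appear as we run through these cycles. This gives at most $(2H)^{\cyc(h)}|R|!$ choices, and $\pi$ determines $\theta$.

(b) Let $E$ be a product of idempotents with disjoint supports in $[n]$, one of which is $e'$. For any permutation $h$,
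\[\chi_\lambda(hE)=\chi_\lambda(e'hE)=\chi_\lambda\big(h\,(h^{-1}e'h)\,E\big).\]
So we may add the translate of $e'$ by $h$ to the factors, and continue as long as the supports stay disjoint.

Start from $\chi_\lambda(ge_\nu)\neq0$. We find that the product of the translates of $e_\nu$ to $R,Rg,\ldots,Rg^{H-1}$ is non-zero on $V_\lambda$. Hence $d_\lambda\geq d_\nu^H$.

Now take $Y$ from \eqref{eq_pieri} with $q=N$. The average of the conjugates of $e_Y$ in $\sym(R)$ acts on $V_\nu$ as a non-zero scalar. So $e_\nu$ is a combination of elements $\tau e_{Y'}$, with $\tau\in\sym(R)$ and $Y'$ conjugate to $Y$. This remains true after we split the blocks of each $Y'$ according to height.

Thus $\chi_\lambda(g_\theta e_{Y'})\neq0$ for some $\theta$ and some $Y'$ with at most $2HN$ blocks, each of constant height. Translate each block along its towers. We find that $V_\lambda$ embeds in the representation induced from a linear character of a Young subgroup with at most $4H^2N$ blocks, which cover all but at most $k+2H|\nu^{[N]}|$ points. The induced character is bounded by $n^{k+2H|\nu^{[N]}|}(4H^2N)^{\cyc}$, and \eqref{eq_cyc} finishes the proof.
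\end{proof}

\subsection{The main estimate}
Apply this construction to each of $g_1,\ldots,g_r$. From now on $k=k_H$ and $J_H$ are the total numbers of points on short cycles and of short cycles. Likewise $z$, $z_{<H}$ and $z_{\geq H}$ denote products over $j$. For $\boldsymbol\nu=(\nu_j)$ with $\nu_j\vdash|R_j|$, put
\[Z_{\boldsymbol\nu}=\EE\prod_jF_{\nu_j}(w_j),\qquad\Delta=\max_jd_{\nu_j},\qquad K=\max(k,n^\eta).\]

\begin{prp}\label{prp_main}
There are $A_0,H_0,c_1>0$, depending only on $d$ and the words, with the following property. Fix $H\geq H_0$ and let $n$ be large. Then for all $g_1,\ldots,g_r$ and all $\boldsymbol\nu$ with $\Delta^H\geq n^{A_0K}$,
\[|Z_{\boldsymbol\nu}|\leq\Delta^{-c_1H}.\]
\end{prp}

The proof is given in Section \ref{sec_proof}. We enlarge the constants so that $H_0$ is an integer, $H_0\geq5/\eta$, $c_1H_0\geq2r$ and $c_1A_0\geq2$. Let $P(\mathbf g)$ be the probability that $w_j(\sigma)$ is conjugate to $g_j$ for all $j$. Summing with \eqref{eq_zeta}, we obtain
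\begin{equation}\label{eq_trunc}
z\,P(\mathbf g)=\sum_{\Delta^H<n^{A_0K}}Z_{\boldsymbol\nu}+O(n^{-K}).
\end{equation}

\section{Asymptotics}

\subsection{The local limit theorem}
We call $\mathbf g=(g_j)$ \emph{regular} if $k_{H_0}\leq n^\eta$. The next statement gives the one in the introduction, with $\eps=1/H_0$.

\begin{thm}\label{thm_llt}
Uniformly for regular $\mathbf g$, we have $z\,P(\mathbf g)=\kappa(\mathbf g)+O(n^{-c_0/4})$.
\end{thm}

\begin{proof}
Use \eqref{eq_trunc} with $H=H_0$, so that $K=n^\eta$, and expand the remaining $F_{\nu_j}$ in characters. By Lemma \ref{lem_deg}(a), for $N=\lfloor n^{\eta/(4L)}\rfloor$ we have $|\nu_j^{[N]}|=O(n^\eta)$. By Lemma \ref{lem_towers}(b), every $\lambda$ that occurs satisfies $\|\chi_\lambda\|_{2L}\leq n^{O(n^\eta)}$. This gives $\|\chi_\lambda\|_{2L}\leq d_\lambda^{3\eta}$ when $d_\lambda\geq\exp(n^{2\eta})$, and Lemma \ref{lem_deg}(b) gives the same bound otherwise.

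By Lemma \ref{lem_towers}(b) and \eqref{eq_LS},
\[\sum_\nu|a(\lambda,\nu)|\leq\zeta\big(d_\lambda^{1/H}\big)\max_\theta|\chi_\lambda(g_\theta)|\leq Cd_\lambda^{\eta+5/H}\leq Cd_\lambda^{2\eta}.\]
Non-linear characters have degree at least $n-1$. So by Corollary \ref{cor_sum}, the tuples containing one contribute $O(n^{-c_0/4})$.

If $\chi_\lambda$ is linear, then $a(\lambda,\nu)=0$ unless $d_\nu=1$, and $\sum_\nu a(\lambda,\nu)=\chi_\lambda(g)$. The tuples of linear characters therefore contribute
\[\sum_{I\subset[r]}\ \prod_{j\in I}\sgn(g_j)\cdot\EE\prod_{j\in I}\sgn(w_j)=\kappa(\mathbf g).\qedhere\]
\end{proof}

\subsection{Permutations with many short cycles}
Suppose the $g_j$ have $J$ cycles in total with lengths in some range below $H$. The corresponding factor of $z$ is at least a product of at most $rH$ factorials whose arguments sum to $J$. So it is at least
\begin{equation}\label{eq_fact}
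\big(J/(erH)\big)^J.
\end{equation}

\begin{prp}\label{prp_short}
There are $H_1\geq H_0$ and $\delta>0$, depending only on $d$ and the words, such that for every $\mathbf g$ that is not regular,
\[P(\mathbf g)\leq n^{-\delta k_{H_1}}/z_{\geq H_1}.\]
\end{prp}

\begin{proof}
Fix $H\geq H_0$. Then $K=k_H$ and $J_H\geq n^\eta/H$. Take $x=\lfloor n^{\eta/(4L)}\rfloor$. By Lemma \ref{lem_towers}(a) and \eqref{eq_wordcyc},
\[\EE\prod_jU_j(w_j)\leq z_{<H}\,(2H/x)^{J_H}(n+1)^{x^{2L}}\leq z_{<H}\,n^{-\eta J_H/(5L)}.\]
Using $|F_\nu|\leq d_\nu^2U$ in \eqref{eq_trunc}, we get
\begin{equation}\label{eq_oneH}
P(\mathbf g)\leq C\,n^{3rA_0k_H/H}\cdot n^{-\eta J_H/(5L)}/z_{\geq H}.
\end{equation}

Choose $H_1$ with $3rA_0/\log(H_1/H_0)\leq\eta/(30L)$, and write $J=J_{H_1}$. A cycle of length $\ell<H_1$ contributes at most $\ell\sum_{H>\ell}H^{-2}\leq1$ to $\sum_{H=H_0}^{H_1}k_H/H^2$. So this sum is at most $J$, and some $H$ in the range has $k_H/H\leq J/\log(H_1/H_0)$. We use \eqref{eq_oneH} for this $H$.

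Either $J_H\geq J/2$, or \eqref{eq_fact} gives $z_{\geq H}\geq n^{\eta J/4}z_{\geq H_1}$. In both cases $P(\mathbf g)\leq n^{-\eta J/(20L)}/z_{\geq H_1}$. Finally, $J\geq k_{H_1}/H_1$.
\end{proof}

\subsection{The number of permutation representations}
Put $u_m(n)=h_n(\ZZ/m\ZZ)/n!$. This is the sum of $1/z(g)$ over the classes with $g^m=1$, and it is the $n$-th coefficient of $E(x)=\exp(\sum_{t\mid m}x^t/t)$. Let $\rho>0$ solve $\sum_{t\mid m}\rho^t=n$, so that $\rho\leq n^{1/m}$ and $\rho\sim n^{1/m}$. Hayman's theorem \cite{Hay} gives $u_m(n)\sim E(\rho)\rho^{-n}/\sqrt{2\pi mn}$. Explicitly \cite{Mul2},
\begin{equation}\label{eq_mul}
h_n(\ZZ/m\ZZ)\sim K_m\,(n/e)^{n(1-1/m)}\,e^{B_m(n)},\qquad B_m(n)=\sum_{t\mid m,\ t<m}\frac{n^{t/m}}t,
\end{equation}
where $K_m=m^{-1/2}$ for odd $m$ and $K_m=m^{-1/2}e^{-1/(2m)}$ for even $m$.

\begin{lem}\label{lem_tail}
(a) For even $m$, the sum of $\sgn(g)/z(g)$ over the classes with $g^m=1$ is $o(u_m(n))$.

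(b) Fix $H$ and $\eps,\delta>0$, and let all the $m_j$ be large in terms of them. Sum over the tuples of classes with $g_j^{m_j}=1$ and $k_H\geq n^\eps$. Then both $\sum n^{-\delta k_H}/z_{\geq H}$ and $\sum1/z$ are $o(\prod_ju_{m_j}(n))$.
\end{lem}

\begin{proof}
(a) The sum is the $n$-th coefficient of $\exp(\sum_{t\mid m}(-1)^{t-1}x^t/t)$. On $|x|=\rho$ we have $\mathrm{Re}(x-x^2/2)\leq\rho^2/2+1/4$. Cauchy's estimate then bounds the coefficient by $e^{1/4-\rho}E(\rho)\rho^{-n}$.

(b) We have $u_m(n-k)\leq E(\rho)\rho^{k-n}=O(n^{1/2+k/m}u_m(n))$. Given $k_H=k$, there are at most $(2r)^k$ possibilities for the short cycle types. If all $m_j\geq2/\delta$, the first sum divided by $\prod_ju_{m_j}(n)$ is therefore
\[O\Big(n^{r/2}\sum_{k\geq n^\eps}(2r\,n^{-\delta/2})^k\Big)=o(1).\]
By \eqref{eq_fact} we have $z_{<H}\geq n^{\eps k_H/(2H)}$, so the second sum is bounded by one of the first kind.
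\end{proof}

\begin{dff}\label{def_csts}
For $\Gamma$ as in \eqref{eq_gamma}, let $\kappa_\Gamma$ be the number of even sets $I$, including the empty set, such that $m_j$ is odd for all $j\in I$. Put
\[C_\Gamma=-\frac12\sum_{j=1}^r\Big(1-\frac1{m_j}\Big),\qquad
A_\Gamma=\kappa_\Gamma\,(2\pi)^{C_\Gamma}\prod_{j=1}^rK_{m_j},\qquad
B_\Gamma(n)=\sum_{j=1}^rB_{m_j}(n).\]
\end{dff}

\begin{thm}\label{thm_permrep}
If all the $m_j$ are sufficiently large, then $h_n(\Gamma)\sim A_\Gamma\,n^{C_\Gamma}e^{B_\Gamma(n)}\,n!^{1+\mu_\Gamma}$.
\end{thm}

\begin{proof}
The number $h_n(\Gamma)/n!^d$ is the sum of $P(\mathbf g)$ over the tuples of classes with $g_j^{m_j}=1$. By Proposition \ref{prp_short} and Lemma \ref{lem_tail}(b), the irregular tuples contribute $o(\prod_ju_{m_j}(n))$ both to this sum and to $\sum1/z$. So Theorem \ref{thm_llt} gives
\[\frac{h_n(\Gamma)}{n!^d}=\sum\frac{\kappa(\mathbf g)}{z}+o\Big(\prod_ju_{m_j}(n)\Big).\]
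Permutations of odd order are even. By Lemma \ref{lem_tail}(a), the right-hand side is therefore $(\kappa_\Gamma+o(1))\prod_ju_{m_j}(n)$. Now apply \eqref{eq_mul} and Stirling's formula.
\end{proof}

\subsection{The number of subgroups}

\begin{thm}\label{thm_subgrps}
If all the $m_j$ are sufficiently large, then $s_n(\Gamma)\sim A_\Gamma\,n^{1+C_\Gamma}e^{B_\Gamma(n)}\,n!^{\mu_\Gamma}$.
\end{thm}

\begin{proof}
We may assume $\mu_\Gamma\geq1/2$. Put $a_n=h_n(\Gamma)/n!$. The proportion of intransitive homomorphisms is at most $\sum_{1\leq k\leq n/2}a_ka_{n-k}/a_n$. By Theorem \ref{thm_permrep}, the $k$-th term is at most $e^{O(\sqrt k)}\binom nk^{-1/2}$. Since $\binom nk\geq n2^{k-2}$, the sum tends to $0$. The number of transitive homomorphisms is $(n-1)!\,s_n(\Gamma)$, so $s_n(\Gamma)\sim na_n$.
\end{proof}

\begin{cor}\label{cor_max}
If all the $m_j$ are sufficiently large, the image of a uniform homomorphism $\Gamma\to\sym_n$ contains $\alt_n$ with probability tending to $1$. In particular, almost all subgroups of index $n$ are maximal.
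\end{cor}

\begin{proof}
Choose $w_0$ such that $w_0,w_1,\ldots,w_r$ are independent. We sum Theorem \ref{thm_llt} for this family over the regular tuples of classes in which $g_j^{m_j}=1$ for $j\geq1$ and $g_0$ lies in no transitive group other than $\alt_n$ or $\sym_n$.

Almost all permutations have the latter property \cite{LP}. Together with Markov's inequality for the short cycles of $g_0$, and Lemma \ref{lem_tail}(b) for the other $g_j$, this shows that requiring regularity and this property discards a proportion $o(1)$ of $\sum1/z$. The even sets containing $0$ are negligible because $\sgn$ has mean zero. So these tuples account for $(1+o(1))h_n(\Gamma)$ homomorphisms, almost all of which are transitive.
\end{proof}

\section{Proof of Proposition \ref{prp_main}}\label{sec_proof}

In this section $C$ and $c$ do not depend on $A_0$ or $H$, and we take $A_0$ and $H_0$ large in terms of them. Put
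\[q=\lfloor n^{\eta/(40L^3)}\rfloor,\qquad N=q^{9L^2},\qquad b=\max_j|\nu_j^{[N]}|.\]
Then $(n+1)^{(4H^2N)^{2L}}\leq n^K$. Lemma \ref{lem_towers}(a), \eqref{eq_cyc} and \eqref{eq_wordcyc} also give
\begin{equation}\label{eq_mass}
\|U_j\|_2\leq n^{2K},\qquad\Big(\EE\prod_jU_j(w_j)^2\Big)^{1/2}\leq n^{2K}.
\end{equation}

\subsection{Thin diagrams}
Suppose first that $n^b\leq\Delta^\eta$. Expand the $F_{\nu_j}$ in characters. By Lemma \ref{lem_towers}(b), every tuple that occurs has largest degree $D\geq\Delta^H\geq n^{A_0K}$. If $A_0,H\geq2/\eta$, then
\[\|\chi_{\lambda_j}\|_{2L}\leq n^{2K+2Hb}\leq D^{3\eta},\qquad
|a(\lambda_j,\nu_j)|\leq\|F_{\nu_j}\|_2\leq\Delta^2n^{2K}\leq D^{2\eta}.\]
Corollary \ref{cor_sum} gives $|Z_{\boldsymbol\nu}|\leq C\Delta^{-c_0H/4}$, which suffices.

\subsection{Thick diagrams}
Now suppose $n^b>\Delta^\eta$. After renumbering, $\xi=\nu_1^{[N]}$ has $b$ boxes. Put $B=\sum_j|\nu_j^{[q]}|$. Our assumptions and Lemma \ref{lem_deg}(a) give
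\begin{equation}\label{eq_sizes}
Hb\geq\eta A_0K,\qquad B\leq Cb,\qquad B\leq rn/H.
\end{equation}
Each of the first $N-q$ rows of $\nu_1^{[q]}$ is at least as long as the first row of $\xi$, and likewise for columns. So all the hook lengths of $\xi$ are at most $4B/N$.

By \eqref{eq_pieri}, $R_j$ splits into at most $2q$ blocks, with Young subgroup $Y_j$, and $|\nu_j^{[q]}|$ other roots, which we call \emph{marked}. Choose a set $S$ of $b$ marked roots in $R_1$. Put $E_j=e_{Y_j}$ for $j>1$ and $E_1=e_{Y_1}e_\xi$, with $e_\xi$ supported on $S$. Since $\xi\subset\nu_1^{[q]}$, each $E_j$ is a non-zero orthogonal projection of $V_{\nu_j}$. Define
\[\psi_j(\theta)=\chi_{\nu_j}(E_j\theta\theta_0^{-1})/\chi_{\nu_j}(E_j),\]
where $\theta_0$ is the gluing permutation of $g_j$. These functions have three properties:
\begin{itemize}
\item $|\psi_j|\leq1$;
\item $\psi_j(y\theta)=\epsilon_{Y_j}(y)\psi_j(\theta)$ for $y\in Y_j$;
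\item the function $s\mapsto\psi_1(s\theta)$ on $\sym(S)$ is a combination of matrix coefficients of $V_\xi$.
\end{itemize}
By Schur's lemma, $d_{\nu_j}\chi_{\nu_j}(\theta_0^{-1}\theta)$ is $d_{\nu_j}^2$ times the average of $\psi_j(\theta)$ over the conjugates of $E_j$. We will show that for any choice of conjugates,
\begin{equation}\label{eq_goal}
\Big|\EE\prod_jF_{\psi_j}(w_j)\Big|\leq n^{2K-cHb}.
\end{equation}
This gives $|Z_{\boldsymbol\nu}|\leq\Delta^{2r+2H/A_0-c\eta H}$, and hence the proposition.

\subsection{Threads and windows}
A \emph{configuration} is a tuple $\omega=(\sigma,\pi_1,\ldots,\pi_r)$ such that $w_j(\sigma)=\pi_j^{-1}(g_j)_{\theta_j}\pi_j$ for some, necessarily unique, $\theta_j$. Give each configuration the mass $(n!^d\prod_j|R_j|!)^{-1}$, and put $\Psi(\omega)=\prod_j\psi_j(\theta_j)$. The expectation in \eqref{eq_goal} is the integral of $\Psi$. By \eqref{eq_mass} and Cauchy--Schwarz, the configurations whose $\sigma$ lies in an event $\mathcal E$ have total mass at most $n^{2K}\PP(\mathcal E)^{1/2}$.

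Consider the Schreier graph of $\sigma$. The \emph{thread} of a tower of $g_j$ with root $\rho$ and height $h$ is the non-backtracking path that starts at $\rho\pi_j$ and reads $w_j^h$. It ends at $\rho\theta_j\pi_j$. In the same way, the short cycles give closed paths. Together these paths cross every edge exactly once for each occurrence of its generator in the words. We call the crossings \emph{steps}, so an edge carries at most $L$ steps.

Fix a \emph{label} in $[q]$ for each marked root, using each label at most $\lceil B/q\rceil$ times. The thread and its steps inherit this label. Steps on short cycles get the label $0$, and all other steps have no label.

Put $W=2L+1$. Divide the first $W\lfloor H/W\rfloor$ steps of each thread rooted in $S$ into \emph{windows} of $W$ consecutive steps. There are at least $Hb/(2W)$ windows. The \emph{tag} of a window is the pair $(\Lambda,\Lambda')$, where $\Lambda$ is the set of labels of the steps on its first edge other than its own first step, and $\Lambda'$ is defined likewise for its last edge.

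A window with label $a$ is \emph{good} if $\{a\}$, $\Lambda$ and $\Lambda'$ are pairwise disjoint subsets of $[q]$. A configuration is \emph{good} if it has at least $Hb/(4W)$ good windows. The next two lemmas together prove \eqref{eq_goal}.

\subsection{Rewiring}

\begin{lem}\label{lem_good}
The integral of $\Psi$ over the good configurations has modulus at most $n^{2K-cHb}$.
\end{lem}

\begin{proof}
The \emph{color} of a thread records $j$, its height, its block or label, and whether its root is in $S$. The \emph{state} of a step records the color of its thread, its number along the thread, and the tag of its window if it has one. Steps on short cycles get pairwise distinct states. The \emph{type} of an edge is the set of states of its steps. The number of types not involving the label $0$ is $O_H(q^{3L^2})$.

Suppose we permute the heads of some edges of the same type, keeping the positions of the roots and of the short cycles. A new thread then follows old threads, switching only between threads of the same color and at the same step number. So we obtain a configuration, in which $\theta_j$ is replaced by $y_j\theta_j$ for a color-preserving permutation $y_j$. A new window consists of pieces of old windows with a common tag, and its end edges carry the labels listed in that tag. So the types of the edges at each vertex are unchanged.

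\emph{Two sets of edges.} Given a partition $[q]=Q_*\sqcup Q'\sqcup Q''$, call a window \emph{active} if its label is in $Q_*$, $\Lambda\subset Q'$ and $\Lambda'\subset Q''$. For a random partition, a good window is active with probability at least $3^{-2L}$. So for a good configuration we can choose a partition with $p\geq cHb$ active windows. We make this choice depend only on the number of edges of each type.

The first edge of an active window carries exactly one step with label in $Q_*$, and none with label in $Q''$. Its last edge carries exactly one step with label in $Q_*$, and none with label in $Q'$. Hence these $2p$ edges are distinct. Threads with labels in $Q_*$ use them only in the first and last steps of active windows.

Call two active windows equivalent if their first edges have the same type and their last edges have the same type. There are $T=O_H(q^{6L^2})$ classes. Let $G$ be the group of permutations of the active windows that preserve each class.

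For $\alpha,\beta\in G$ we define a configuration $\omega^{\alpha,\beta}$. Reconnect the first edges so that the initial vertex of each window $P$ leads into the interior of $P\alpha$. Reconnect the last edges so that the interior of $P$ leads to the final vertex of $P\beta$. The interiors, the partition of $[q]$ and the classes do not change. So the families $\{\omega^{\alpha,\beta}\}$, each of size $|G|^2$, partition the good configurations. It suffices to bound the mean of $\Psi$ on one family by $n^{-cHb}$.

\emph{The effect on $\Psi$.} We split the permutations $y_j$ into four commuting parts.
\begin{itemize}
\item On the unmarked roots, $y_j$ is a product over step numbers of elements of $Y_j$, each depending only on $\alpha$ or only on $\beta$. These parts multiply $\Psi$ by a sign of the form $u(\alpha)v(\beta)$.
\item On the roots with labels in $Q'$, the $y_j$ depend only on $\alpha$.
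\item On the roots with labels in $Q''$, they depend only on $\beta$.
\item On the roots with labels in $Q_*$, only roots in $S$ move, and they move by $\gamma_1\gamma_2\cdots\gamma_{\lfloor H/W\rfloor}$. Here $\gamma_l$ is the permutation of the old threads induced by $\alpha\beta$ on their $l$-th windows.
\end{itemize}
The second and third parts together take at most $n^B$ values. Summing over these values, we write $\Psi(\omega^{\alpha,\beta})$ as a sum of at most $n^B$ terms $u(\alpha)v(\beta)\Phi(\alpha\beta)$, with all factors bounded by $1$.

Consider a class of size $p_i$. As a function on the corresponding factor of $G$, each $\Phi$ is a combination of matrix coefficients of the restriction of $V_\xi$ to $\sym_{p_i}$. The constituents of this restriction are indexed by subdiagrams of $\xi$. By the hook length formula, every irreducible representation of $G$ involved in $\Phi$ has degree at least
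\[\prod_i\frac{p_i!}{(4B/N)^{p_i}}\geq\Big(\frac{pN}{4eTB}\Big)^p\geq q^{2p}.\]
Here we used $p\geq B$, which follows from \eqref{eq_sizes} for large $H$. By \eqref{eq_quasi}, the mean of $\Psi$ on the family has modulus at most $n^Bq^{-p}$. For large $H$ this is at most $n^{-cHb}$.
\end{proof}

\subsection{Bad configurations}

\begin{lem}\label{lem_bad}
The probability that $\sigma$ is part of a configuration that is not good is at most $n^{-cHb}$.
\end{lem}

\begin{proof}
For $a\in[q]$, let $B_a$ be the number of threads with label $a$. Let $X_a$ be the subgraph formed by all paths of length at most $W$ that start on one of them. We write $b_1$ for the first Betti number of a graph.

\emph{Bad windows create cycles.} At most $L^2k$ windows have $0$ in their tag. For any other window that is not good, some $a\in[q]$ lies in two of its three sets. We \emph{assign} the window to such an $a$.

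Let $X_a'\subset X_a$ be the union of the threads with label $a$ and the windows assigned to $a$. Both end edges of such a window lie on threads with label $a$. So every leaf of $X_a'$ is an end of one of these threads. Call a vertex \emph{special} if it is such an end or has degree at least $3$ in $X'_a$. There are at most $2b_1(X_a)+4B_a$ special vertices.

Every window assigned to $a$ contains a special vertex. Indeed, one of its end edges carries another step with label $a$. If there were no special vertex, the thread of that step would have to follow the whole window, forwards or backwards. This contradicts Lemma \ref{lem_overlap}.

A vertex lies on at most $2L$ windows. So in a configuration that is not good,
\[\frac{Hb}{4W}\leq L^2k+8LB+4L\sum_ab_1(X_a).\]
By \eqref{eq_sizes}, for large $A_0$ and $H$ this gives $\sum_ab_1(X_a)\geq cHb$.

\emph{Cycles are unlikely.} The graph $X_a$ is traced by reading a fixed set of words from the positions of the roots with label $a$. Explore it in a fixed order, one edge at a time, regarding these positions as visited from the start. An edge is \emph{closing} for $a$ if, when this exploration first crosses it, it leads to a visited vertex. There are at least $b_1(X_a)$ closing edges.

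By \eqref{eq_sizes} there is $C_1$, independent of $H$, such that each $X_a$ has at most $C_1n/q$ vertices and edges. We may also assume that in a configuration each edge lies in at most $C_1$ of the $X_a$.

Let $I\subset[q]$ be a random set of size $\lfloor q/(2C_1)\rfloor$. Given an edge that is closing for $a$, with probability at least $1/(8C_1)$ we have $a\in I$ and the edge lies in no other $X_{a'}$ with $a'\in I$. So for a configuration that is not good, some $I$ has at least $cHb$ such edges.

Now fix $I$ and the positions of the marked roots, and let $\sigma$ be uniform. Explore the $X_a$ with $a\in I$ one after another, revealing values of $\sigma$ as they are needed. At most $\min(n/2,CHB)$ values are revealed. Given the past, each newly revealed edge leads to a uniform vertex in a set of size at least $n/2$. So it is closing with probability at most $2C_1/q$. The edges found above are newly revealed when they close. A union bound over the root positions, the set $I$ and the times of closing bounds the probability in the lemma by
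\[n^B\,2^q\,2^{CHB}\,(2C_1/q)^{cHb}.\]
Since $B\leq Cb$ and $q\leq Hb$, this is at most $n^{-cHb}$ for large $H$, with a smaller $c$.
\end{proof}

\section{Coxeter groups}

\begin{thm}\label{thm_cox}
Let $\mathcal G$ be connected, with $v$ vertices and at least $v$ edges, and let $m$ be odd and large in terms of $v$. Then $\log s_n(\cox)/(n\log n)$ has upper limit $\frac v2-1-\frac v{2m}$, and converges to it along the multiples of $m$.
\end{thm}

\begin{proof}
We draw an action as a graph with an edge of color $i$ for each transposition of $\tau_i$.

\emph{The lower bound.} Call a $v$-tuple of involutions \emph{perfect} if each has exactly one fixed point and any two generate a transitive group. Then any two colors form a path through all the points. For a prime $p\geq v$, the maps $x\mapsto i-x$ on $\ZZ/p\ZZ$, with $i\in[v]$, form a perfect tuple.

Perfect tuples on $a$ and $a'$ points give one on $a+a'-1$ points. Replace a point of the first graph by the second graph, and attach the edge of color $i$ at that point, if there is one, to the fixed point of the $i$-th involution. By Dirichlet's theorem, the numbers $p-1$ have greatest common divisor $2$. So there is a perfect tuple on $m$ points for every large odd $m$.

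Its graph has $m$ vertices and $v(m-1)/2$ edges. In any cover of it, the two-colored components are paths with $m$ vertices, so the cover defines an action of $\cox$. The pointed connected covers of degree $t$ give distinct subgroups of index $mt$. There are asymptotically $t\cdot t!^{v(m-1)/2-m}$ of them \cite[Section 2.1]{LuS}.

\emph{The upper bound.} Deleting edges of $\mathcal G$ can only increase $s_n$, so assume $\mathcal G$ is connected with exactly $v$ edges. Consider an action on $n$ points. As $m$ is odd, the $\tau_i$ are conjugate and have the same number $f$ of fixed points. The graph of the action has $v(n-f)/2$ edges.

For an edge $ij$ of $\mathcal G$, the components colored $i,j$ are $f$ paths with at most $m$ vertices each, and \emph{polygons} with at most $2m$ vertices each. Give a polygon with $t$ vertices the weight $t/(2m)\leq1$. The total weight $w$ is at least $v(n-mf)/(2m)$.

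Fix $K\geq2m$. We claim that at least $w-n/K$ edges can be deleted in turn, each lying on a cycle of length at most $K$ when it is deleted.

If $i$ is a leaf of $\mathcal G$, delete one edge of color $i$ from each polygon using that color, and then forget $i$. Repeating this, we reduce $\mathcal G$ to a cycle of length $\ell\geq3$. Each edge of the remaining colors lies on at most two of the remaining polygons. Group these polygons into clusters connected by shared edges.

If some edge of a cluster lies on only one polygon, start there and follow a spanning tree of the cluster, deleting one edge for each polygon. Otherwise the cluster fills a component of the graph in these $\ell$ colors, with $t$ vertices, $\ell t/2$ edges and weight $\ell t/(2m)$. If $t>K$, the same procedure deletes one edge for each polygon but one, and there are at most $n/K$ such components. If $t\leq K$, delete the $\ell t/2-t+1\geq\ell t/(2m)$ edges outside a spanning tree of the component. This proves the claim.

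At most $e_0=\frac{vn}2(1-\frac1m)+\frac nK$ edges remain, and there are at most $2^{vn}n^{e_0}$ possibilities for them. The action is recovered by listing, for each vertex and color, the colors along a path that restores the missing edge, if there is one. So $h_n\leq e^{O_K(n)}n^{e_0}$. Since $s_n\leq h_n/(n-1)!$ and $K$ is arbitrary, the upper bound follows.
\end{proof}

\end{document}
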